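\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\extp}{{\textstyle\bigwedge}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
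\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\img}{im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\setlist[enumerate]{label=\roman*)}

\begin{document}

\title{Gaussian maps on flag varieties and fusion products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the images of the Gaussian maps of all orders, for any two nef line bundles on an ordinary or symplectic flag variety. In particular, all of these maps are surjective when the two line bundles coincide. We deduce the conjectured presentation of the fusion product of two irreducible representations in types $A$ and $C$. For the same types we obtain the conjecture on Weyl modules truncated at order two and the Schur positivity conjecture of Chari, Fourier and Sagaki for two factors. The proof goes through the singularities of the deformation to the normal cone of the diagonal.
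\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected simple complex group with Lie algebra $\fg$, and let $X=G/B$ be its flag variety. A dominant weight $\lambda$ gives an irreducible representation $V_\lambda$ and a line bundle $L_\lambda$ with $H^0(L_\lambda)=V_\lambda^\vee$. For two dominant weights $\lambda,\mu$, the space $V_\lambda^\vee\otimes V_\mu^\vee$ is filtered by the order of vanishing along the diagonal $\Delta\subset X\times X$:
\[
F^k_{\lambda,\mu}:=H^0(X\times X,\cI_\Delta^k\otimes L_\lambda\boxtimes L_\mu).
\]
Taking the leading term of a section defines the $k$-th \emph{Gaussian map}
\[
\gamma_k\colon F^k_{\lambda,\mu}\longrightarrow H^0(X,S^k\Omega^1_X\otimes L_{\lambda+\mu}).
\]
It is $G$-equivariant with kernel $F^{k+1}_{\lambda,\mu}$, so the tensor product is isomorphic to the sum of the images of the maps $\gamma_k$.

This approach to tensor products is due to Wahl \cite{wahl}. He conjectured that $\gamma_1$ is surjective for ample line bundles, and Kumar proved it \cite{kumar}. For larger $k$ surjectivity can fail already on $\PP^1$, and the problem is to describe the image.

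The same problem arises for the current algebra $\fg[t]=\fg\otimes\CC[t]$. The sum of the images is dual to the \emph{fusion product} $V_\lambda*V_\mu$ of B.~Feigin and Loktev \cite{FL}, a graded cyclic $\fg[t]$-module. Write $\fg=\fn^-\oplus\fh\oplus\fn^+$. For a positive root $\alpha$ choose a root vector $f_\alpha\in\fg_{-\alpha}$ and put
\[
m_\alpha(\lambda,\mu):=\min\{\langle\lambda,\alpha^\vee\rangle,\langle\mu,\alpha^\vee\rangle\}.
\]
The \emph{truncated Weyl module} $W_2(\nu)$ is the $\fg[t]$-module generated by a vector $w$ of weight $\nu$ with relations
\[
\fn^+[t]\,w=0,\qquad (\fh\otimes t)\,w=0,\qquad (\fg\otimes t^2\CC[t])\,w=0,\qquad f_\alpha^{\langle\nu,\alpha^\vee\rangle+1}w=0\quad(\alpha>0).
\]
Let $Q(\lambda,\mu)$ be the quotient of $W_2(\lambda+\mu)$ by the further relations
\[
(f_\alpha\otimes t)^{m_\alpha(\lambda,\mu)+1}w=0\qquad(\alpha>0).
\]
It surjects onto $V_\lambda*V_\mu$. A conjecture usually attributed to E.~Feigin, and formulated for $\SL_n$ in \cite{fourier}, says that this surjection is an isomorphism; see also \cite{FFG}.

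For $\SL_2$ the conjecture follows from \cite{FF}. Fourier \cite{fourier} proved it for $\SL_n$ and several families of weights. These include pairs of multiples of fundamental weights, and the case $\lambda\gg\mu$, which rests on the work of E.~Feigin, Fourier and Littelmann on the PBW filtration \cite{FFL}. Barth and Kus \cite{BK} studied rank two. Two related conjectures were proposed by Chari, Fourier and Sagaki \cite{CFS}. The first identifies $W_2(\nu)$ with the fusion product given by the most even splitting of $\nu$; see \cite{KL} for special cases. The second says that, for fixed $\lambda+\mu$, the representation $V_\lambda\otimes V_\mu$ grows with the numbers $m_\alpha(\lambda,\mu)$.

We treat the groups $\SL_{r+1}$ and $\Sp_{2r}$, with no restriction on the weights. Let $\Psi$ be the set of positive roots whose coroot is a sum of consecutive simple coroots. For $\SL_{r+1}$ these are all the positive roots. For $\Sp_{2r}$ they are the roots $\varepsilon_i-\varepsilon_j$ and $2\varepsilon_i$. A section $s$ of $S^k\Omega_X^1\otimes L_\nu$ can be seen as a function $s(g,y)$ on $G\times\fg/\fb$, homogeneous of degree $k$ in $y$. We write $\deg_\alpha s$ for the degree of the polynomial $z\mapsto s(g,y+zf_\alpha)$, for general $g$ and $y$.

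\begin{MainTheorem}\label{mainA}
Let $G$ be $\SL_{r+1}$ or $\Sp_{2r}$, let $\lambda,\mu$ be dominant weights and let $k\geq0$. For $s\in H^0(S^k\Omega^1_X\otimes L_{\lambda+\mu})$ the following are equivalent:
\begin{enumerate}
\item\label{A-i} $s$ lies in the image of $\gamma_k$;
\item\label{A-ii} $\deg_\alpha s\leq m_\alpha(\lambda,\mu)$ for every positive root $\alpha$;
\item\label{A-iii} $\deg_\alpha s\leq m_\alpha(\lambda,\mu)$ for every $\alpha\in\Psi$.
\end{enumerate}
\end{MainTheorem}

The statement carries over to partial flag varieties, see Remark \ref{rem:partial}.

Call $(\lambda,\mu)$ \emph{balanced} if $|\langle\lambda-\mu,\alpha^\vee\rangle|\leq1$ for all $\alpha\in\Psi$. Every dominant weight $\nu$ is the sum of a balanced pair. Indeed, write $\nu=2\nu_0+\omega_{i_1}+\dots+\omega_{i_l}$, with $\nu_0$ dominant and $i_1<\dots<i_l$, and add the fundamental weights $\omega_{i_j}$ alternately to two copies of $\nu_0$.

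\begin{MainTheorem}\label{mainB}
Let $G$ be $\SL_{r+1}$ or $\Sp_{2r}$ and let $\lambda,\mu$ be dominant weights. Then:
\begin{enumerate}
\item\label{B-i} $Q(\lambda,\mu)\cong V_\lambda*V_\mu$ as graded $\fg[t]$-modules;
\item\label{B-ii} if $(\lambda,\mu)$ is balanced, then $\gamma_k$ is surjective for every $k$, and $W_2(\lambda+\mu)\cong V_\lambda*V_\mu$;
\item\label{B-iii} if $\lambda',\mu'$ are dominant, $\lambda'+\mu'=\lambda+\mu$ and $m_\alpha(\lambda,\mu)\leq m_\alpha(\lambda',\mu')$ for all $\alpha\in\Psi$, then $V_\lambda\otimes V_\mu$ is isomorphic to a direct summand of $V_{\lambda'}\otimes V_{\mu'}$.
\end{enumerate}
\end{MainTheorem}

For $\SL_n$, item \ref{B-iii} is a conjecture of Lam, Postnikov and Pylyavskyy recorded in \cite{DP}, for which Speyer has announced a combinatorial proof \cite{speyer}. As far as we know, the remaining statements were available only in special cases. The conjectures also make sense for other groups, and those of \cite{CFS} for more factors. We do not treat these cases.

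The proof studies the ring $\bigoplus_{\lambda,\mu,k}\img\gamma_k$ as a whole. We show that it is finitely generated and normal. Hence $s$ belongs to it as soon as $s$ has no pole along finitely many boundary divisors, and the main point is to find these divisors. Both steps use a log canonical anticanonical divisor on $X\times X$ having multiplicity $\dim X$ along the diagonal. Log canonicity forces all of its factors but one to be units along a boundary divisor, and this singles out a root.

Anticanonical sections of this kind were introduced by Lakshmibai, Mehta and Parameswaran \cite{LMP} in the setting of Frobenius splittings. They were constructed as products of minors by Lauritzen and Thomsen \cite{LT} in type $A$ and by Thomsen \cite{thomsen} in type $C$. Proposition \ref{prop:lc} is a characteristic zero version of their construction, which we prove in the form we need. The passage from such a divisor to finite generation is familiar from K-stability, see \cite[Appendix A]{BLX}.

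In Section \ref{sec:gauss} we prove the easy implications and recall the link with fusion products. Section \ref{sec:anti} constructs the anticanonical divisors. In Section \ref{sec:cone} we study the deformation to the normal cone and its boundary. The main theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:further} lists some questions. The Appendix contains a lemma on matrices with poles.

\section{Gaussian maps and fusion products}\label{sec:gauss}

Let $G$ be $\SL(E)$ or $\Sp(E)$, of rank $r$. We put $n=\dim E$, so that $n=r+1$ or $n=2r$, and $N=\dim X$. Fix a basis $e_1,\dots,e_n$ of $E$. In the symplectic case we assume that the form pairs $e_p$ with $e_{p'}$, where $p'=n+1-p$. Then the matrices in $\fg$ satisfy $y_{pq}=\pm y_{q'p'}$. The groups $B$, $T$ and $U$ consist of the upper triangular, diagonal and upper unitriangular elements of $G$. The vector $e_1\wedge\dots\wedge e_a$ has weight $\omega_a$ for $1\leq a\leq r$, and we set $\omega_0=0$.

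\begin{Notation}
For $1\leq i<j\leq r+1$ let $\alpha_{ij}\in\Psi$ be the root such that $\langle\omega_k,\alpha_{ij}^\vee\rangle$ equals $1$ for $i\leq k<j$ and $0$ otherwise. Thus $\alpha_{ij}=\varepsilon_i-\varepsilon_j$, except that $\alpha_{i,r+1}=2\varepsilon_i$ in the symplectic case.

For $y\in\fg$ and $c\leq e$, we denote by $y[c,e]$ the block of $y$ formed by the columns $1,\dots,c$ and the rows $e+1,\dots,n$. It depends only on the class of $y$ in $\fg/\fb$.
\end{Notation}

\subsection{Degrees along roots}
We identify sections of $L_\nu$ with functions on $G$ satisfying $f(gb)=\nu(b)f(g)$ for $b\in B$. Sections of $S^k\Omega_X^1\otimes L_\nu$ are then functions on $G\times\fg/\fb$, homogeneous of degree $k$ in the second variable, such that
\begin{equation}\label{eq:equiv}
s(gb,\Ad(b)^{-1}y)=\nu(b)\,s(g,y).
\end{equation}
For $f\in F^k_{\lambda,\mu}$ we have $f(g,g\exp\tau y)=\tau^k\gamma_k(f)(g,y)+O(\tau^{k+1})$.

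\begin{Lemma}\label{lem:degrees}
Let $\alpha$ be a positive root and $s\in H^0(S^k\Omega^1_X\otimes L_{\lambda+\mu})$. Then:
\begin{enumerate}
\item $2\deg_\alpha s\leq\langle\lambda+\mu,\alpha^\vee\rangle$;
\item if $s\in\img\gamma_k$, then $\deg_\alpha s\leq m_\alpha(\lambda,\mu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\varphi\colon\SL_2\to G$ be the homomorphism attached to $\alpha$. For fixed $g$ and $y$ consider the function
\[
(h,x)\longmapsto s\big(g\varphi(h),\ \Ad(\varphi(h))^{-1}y+d\varphi(x)\big),\qquad h\in\SL_2,\ x\in\mathfrak{sl}_2.
\]
Its part of degree $j$ in $x$ is a section of $\cO_{\PP^1}(\langle\lambda+\mu,\alpha^\vee\rangle-2j)$. This gives the first item.

Now let $s=\gamma_k(f)$. Along an arc through $(g,g)$, the coefficient of $\tau^k$ in $f$ depends only on the normal vector that the arc defines. So $s(g,y+zf_\alpha)$ is the coefficient of $\tau^k$ in both of
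\[
f\big(g\exp(-\tau zf_\alpha),\,g\exp\tau y\big),\qquad f\big(g,\,g\exp(\tau y)\exp(\tau zf_\alpha)\big).
\]
Since $f(g_1,g_2)$ is a linear function of $g_1v_\lambda\otimes g_2v_\mu$, where $v_\lambda,v_\mu$ are highest weight vectors, these expressions have degree in $z$ at most $\langle\lambda,\alpha^\vee\rangle$ and $\langle\mu,\alpha^\vee\rangle$ respectively.
\end{proof}

\subsection{Fusion products}
Let $x\otimes t^j\in\fg[t]$ act on $V_\lambda\otimes V_\mu$ as $z_1^jx\otimes1+1\otimes z_2^jx$, with $z_1\neq z_2$. The vector $v_\lambda\otimes v_\mu$ is cyclic, so the degree in $t$ on the enveloping algebra filters this module. The associated graded module is $V_\lambda*V_\mu$. An affine change of $t$ allows us to take $(z_1,z_2)=(0,1)$.

\begin{Lemma}\label{lem:fusion}
For each $k\geq0$ the following holds.
\begin{enumerate}
\item The degree $k$ part of $V_\lambda*V_\mu$ is dual to $\img\gamma_k$.
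\item There is a graded surjection $Q(\lambda,\mu)\to V_\lambda*V_\mu$.
\item There is an injection $W_2(\lambda+\mu)_k^\vee\to H^0(S^k\Omega^1_X\otimes L_{\lambda+\mu})$. It sends $Q(\lambda,\mu)_k^\vee$ to sections satisfying $\deg_\alpha s\leq m_\alpha(\lambda,\mu)$ for all $\alpha>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By the PBW theorem, the $k$-th step of the filtration is the $G$-submodule generated by the vectors $v_\lambda\otimes y_1\cdots y_jv_\mu$ with $y_i\in\fg$ and $j\leq k$. Its annihilator is $F^{k+1}_{\lambda,\mu}$, whence the first item.

For the second item we check the relations on the class of $v_\lambda\otimes v_\mu$. For $j\geq2$ the element $x\otimes t^j$ acts as $x\otimes t$, which has lower degree. The elements of $\fh\otimes t$ rescale $v_\lambda\otimes v_\mu$. This vector is killed by $(f_\alpha\otimes t)^{\langle\mu,\alpha^\vee\rangle+1}$ and by $(f_\alpha\otimes(t-1))^{\langle\lambda,\alpha^\vee\rangle+1}$. The other relations already hold in the tensor product.

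Finally, the ideal $\fg\otimes t^2\CC[t]$ acts trivially on $W_2(\lambda+\mu)$. So $W_2(\lambda+\mu)_k$ is a quotient of $S^k\fg\otimes V_{\lambda+\mu}$, hence a finite dimensional $G$-module, and it is spanned by the vectors $g\cdot(y\otimes t)^kw$. To a linear form $\phi$ on it we attach
\[
s_\phi(g,y):=\phi\big(g\cdot(y\otimes t)^kw\big).
\]
The operators $y\otimes t$ commute and $\fb\otimes t$ kills $w$. Therefore $s_\phi$ depends only on $y$ modulo $\fb$ and satisfies \eqref{eq:equiv}. The map $\phi\mapsto s_\phi$ is injective. If $\phi$ factors through $Q(\lambda,\mu)$, the binomial formula gives the bound on $\deg_\alpha s_\phi$.
\end{proof}

\section{Anticanonical divisors through the diagonal}\label{sec:anti}

\subsection{Minors as leading terms}
We start with the fundamental weights. The empty minor is always understood to be $1$.

\begin{Lemma}\label{lem:minors}
Let $0\leq a,b\leq r$, put $c=\min(a,b)$ and $e=\max(a,b)$, and let $0\leq d\leq\min(c,n-e)$. There is a $G$-equivariant section $M^d_{ab}$ of $L_{\omega_a}\boxtimes L_{\omega_b}$ with values in $\extp^{c-d}E\otimes\extp^{e+d}E$ such that:
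\begin{enumerate}
\item its coordinates lie in $F^d_{\omega_a,\omega_b}$;
\item the nonzero coordinates of $\gamma_d(M^d_{ab})(1,y)$ are, up to sign, the minors of size $d$ of $y[c,e]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\tau\neq0$ consider the following vector in $\extp^{a+b}(E\oplus E)$:
\[
M(g_1,g_2,\tau):=\tau^{-c}\bigwedge_{l\leq a}(\tau g_1e_l,-g_1e_l)\wedge\bigwedge_{l\leq b}(0,g_2e_l).
\]
Its component in $\extp^{c-d}E\otimes\extp^{e+d}E$ has the form $\tau^{-d}M^d_{ab}(g_1,g_2)$, and this defines $M^d_{ab}$. Take $g_1=1$ and $g_2=\exp\tau y$. For $l\leq c$ we have
\[
(\tau e_l,-e_l)\wedge(0,g_2e_l)=\tau\,(e_l,\,ye_l+O(\tau))\wedge(0,g_2e_l).
\]
So $M(1,\exp\tau y,\tau)$ is regular at $\tau=0$, with value
\[
\pm\bigwedge_{l\leq c}(e_l,ye_l)\wedge\bigwedge_{l\leq e}(0,e_l).
\]
Both claims follow by expanding this product and using equivariance.
\end{proof}

For such a pair $(a,b)$ we put $d(a,b)=\min(c,n-e)$. We let $\Lambda_{ab}$ be the span of the coordinates of $M_{ab}^{d(a,b)}$, which is a $G$-stable linear system.

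\subsection{A log canonical divisor}
Consider the set of pairs
\[
\cA:=\{(k,k),\ (k,k-1)\mid 1\leq k\leq r\}\cup\{(0,r)\},
\]
and let $\cA'$ be obtained from it by exchanging the two entries of each pair. For singularities of pairs we follow \cite{KM}.

\begin{Proposition}\label{prop:lc}
Choose general elements $f_{ab}\in\Lambda_{ab}$, for $(a,b)\in\cA$, and let $H$ be the divisor of $f=\prod f_{ab}$. Then $H$ is anticanonical, the pair $(X\times X,H)$ is log canonical, and $H$ has multiplicity $N=\sum_{\cA}d(a,b)$ along $\Delta$. The same holds for $\cA'$.
\end{Proposition}

\begin{proof}
The proof is the same for both sets. We have $\sum_\cA\omega_a=\sum_\cA\omega_b=2(\omega_1+\dots+\omega_r)$, so $H$ is anticanonical.

For $(a,b)\in\cA$ with $d=d(a,b)>0$, let $\delta_{ab}$ be the minor of $y$ with rows $e+1,\dots,e+d$ and columns $c-d+1,\dots,c$. Its antidiagonal consists of all the entries $y_{pq}$ with $p>q$ and $p+q=a+b+1$. The number $a+b+1$ takes each of the values $3,\dots,2r+1$ once. For both groups, the entries with $p>q$ and $p+q\leq2r+1$ form a system of coordinates on $\fn^-$. Hence the antidiagonals partition these coordinates, and $\sum d(a,b)=N$.

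Give $y_{pq}$ the weight $(p-q)^2$. This is compatible with $y_{pq}=\pm y_{q'p'}$. By the rearrangement inequality, the antidiagonal term is the only term of largest weight in $\delta_{ab}$. So the only term of largest weight in $\prod\delta_{ab}$ is, up to sign, the product of the coordinates.

Use the chart $(x,y)\mapsto(\exp x,\ \exp x\exp y)$ of $X\times X$, with $x,y\in\fn^-$. By Lemma \ref{lem:minors} there is a product $f_0$ of elements of the systems $\Lambda_{ab}$ such that
\[
f_0(0,y)=\prod\delta_{ab}(y)+(\text{terms of degree}>N).
\]
Now give $y_{pq}$ the weight $C-(p-q)^2$ and the coordinates of $x$ the weight $C^2$, with $C\gg0$. The part of lowest weight of $f_0$ is a squarefree monomial. Rescaling the coordinates degenerates $f_0$ to this monomial. Since the log canonical threshold is lower semicontinuous \cite{DK}, the divisor of $f_0$ is log canonical at the origin.

Let $\mathfrak a$ be the product of the base ideals of the systems $\Lambda_{ab}$. It contains $f_0$, so $(X\times X,\mathfrak a)$ is log canonical at a point of $\Delta$. The locus where this pair is not log canonical is closed and $G$-stable. As $\Delta$ is the only closed orbit, that locus is empty.

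Take a log resolution of all the base ideals. On it the moving parts of the systems $\Lambda_{ab}$ are free. By Bertini's theorem their general members, together with the fixed and exceptional divisors, have simple normal crossings. Therefore $(X\times X,H)$ is log canonical. Finally, the multiplicity of $H$ along $\Delta$ is at least $N$ by Lemma \ref{lem:minors}, and at most $\operatorname{codim}\Delta=N$ by log canonicity.
\end{proof}

\section{Deformation to the normal cone}\label{sec:cone}

In this section we assume $N\geq2$. Let $R=\bigoplus_{\lambda,\mu}H^0(L_\lambda\boxtimes L_\mu)$ be the ring of functions on $Y=G/U\times G/U$. Recall that $Y$ is the open subset of $\Spec R$ where none of the spaces of sections of weight $(\omega_a,0)$ or $(0,\omega_a)$ vanishes identically. Put $F^k_{\lambda,\mu}=F^0_{\lambda,\mu}$ for $k<0$ and define
\[
S:=\bigoplus_{\lambda,\mu}\bigoplus_{k\in\ZZ}F^k_{\lambda,\mu}\,\tau^{-k}\subset R[\tau^{\pm1}],\qquad Z:=\Spec S,\qquad Z_0:=\Spec S/\tau S.
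\]
Then $S/\tau S=\bigoplus_{\lambda,\mu,k}\img\gamma_k$. This ring is a domain, because orders of vanishing along $\Delta$ add under products.

Let $Z^\circ\subset Z$ be the preimage of $Y$. As $Y$ is quasi-affine, $Z^\circ$ is the deformation of $Y$ to the normal bundle of the preimage of $\Delta$, and $\cO(Z^\circ)=S$. In particular $Z^\circ$ is smooth, and so is its divisor
\[
Z_0^\circ:=Z^\circ\cap Z_0=G\times^B(\fg/\fb\times T\times T).
\]
Here $(g,y,h_1,h_2)$ stands for the normal vector defined by the arc $(gh_1U,\ g\exp(\tau y)h_2U)$. Given $\lambda$ and $\mu$, a section $s\in H^0(S^k\Omega_X^1\otimes L_{\lambda+\mu})$ defines a regular function on $Z_0^\circ$:
\begin{equation}\label{eq:tilde}
\tilde s(g,y,h_1,h_2):=\lambda(h_1)\,\mu(h_2)\,s(g,y).
\end{equation}
For $s=\gamma_k(f)$ it is the restriction of $f\tau^{-k}$. Since $\tilde s$ is homogeneous of degree $(\lambda,\mu,k)$, we get
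\begin{equation}\label{eq:criterion}
s\in\img\gamma_k\iff\tilde s\text{ extends to a regular function on }Z_0.
\end{equation}

With $f$ as in Proposition \ref{prop:lc}, we set
\[
\sigma:=f\tau^{-N}=\prod_{(a,b)\in\cA}f_{ab}\,\tau^{-d(a,b)}\in S.
\]
We define $\sigma'$ in the same way from $\cA'$. Neither is divisible by $\tau$.

\begin{Lemma}\label{lem:fg}
The ring $S$ is finitely generated and normal, and $Z\setminus Z^\circ$ has codimension at least two in $Z$.
\end{Lemma}

\begin{proof}
Let $P$ be the blow-up of $X\times X$ along $\Delta$. Denote by $D_\Delta$ its exceptional divisor and by $\tilde H$ the strict transform of $H$. Then $S$ is the Cox ring of $P$. For small rational $\epsilon>0$ the pair $(X\times X,(1-\epsilon)H)$ is klt and log Fano. Its crepant pullback is
\[
\big(P,\ (1-\epsilon)\tilde H+(1-\epsilon N)D_\Delta\big).
\]
This is a klt pair with effective boundary, whose anti-log canonical divisor is nef and big. After perturbing the boundary by Kodaira's lemma it becomes a klt log Fano pair. A $\mathbb Q$-factorial variety with such a boundary has finitely generated Cox ring, by \cite[Corollary 1.3.2]{BCHM}. The other assertions follow from $S=\cO(Z^\circ)$ and the smoothness of $Z^\circ$.
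\end{proof}

\subsection{Arcs in the special fibre}\label{sub:arcs}
Let $\cO\supset\CC$ be a discrete valuation ring, with fraction field $K$ and valuation $v$. Consider a morphism $\Spec\cO\to Z_0$ sending the generic point into $Z_0^\circ$. Since $X$ is proper and $G\to X$ is Zariski locally trivial, the generic point is represented by
\[
(g,y,h_1,h_2),\qquad g\in G(\cO),\quad y\in\fn^-(K),\quad h_1,h_2\in T(K).
\]
Let $\pi(c,e)\geq0$ be the largest order of pole of a minor of $y[c,e]$, of any size. Put
\[
p_k=v(\omega_k(h_1)),\qquad q_k=v(\omega_k(h_2)).
\]
We apply Lemma \ref{lem:minors} and \eqref{eq:tilde}, recalling that $g$ is invertible over $\cO$. The smallest valuation of a coordinate of $M_{ab}^d\tau^{-d}$, for all $d$ together, is
\begin{equation}\label{eq:order}
p_a+q_b-\pi(\min(a,b),\max(a,b)).
\end{equation}
These coordinates belong to $S$, so \eqref{eq:order} is nonnegative. In particular $p_k,q_k\geq0$.

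For $1\leq k\leq r$ write $\pi_k=\pi(k,k)$ and $\pi'_k=\pi(k-1,k)$. We agree that $p_k,q_k,\pi_k,\pi_k'$ are zero for $k=0$ and $k=r+1$. Define
\begin{equation}\label{eq:abc}
\begin{aligned}
a_k&=p_k+q_{k-1}-\pi'_k,\qquad b_k=p_{k-1}+q_k-\pi_k' &&(1\leq k\leq r+1),\\
c_k&=p_k+q_k-\pi_k &&(0\leq k\leq r+1).
\end{aligned}
\end{equation}
Apart from $c_0=c_{r+1}=0$, these are the numbers \eqref{eq:order} for the pairs in $\cA$ and $\cA'$. So they are nonnegative integers, and
\begin{equation}\label{eq:sigma}
\sum a_k+\sum c_k\leq v(\sigma),\qquad\sum b_k+\sum c_k\leq v(\sigma').
\end{equation}
The block $y[k-1,k]$ is contained in $y[k-1,k-1]$ and in $y[k,k]$. Hence $\pi'_k\leq\pi_{k-1}$ and $\pi_k'\leq\pi_k$. Computing $a_k-c_{k-1}$ and $a_k-c_k$ we find
\begin{equation}\label{eq:steps}
p_k-p_{k-1}\leq a_k,\qquad q_{k-1}-q_k\leq a_k\qquad(1\leq k\leq r+1).
\end{equation}

\begin{Lemma}\label{lem:interior}
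If all the $p_k$ and $q_k$ vanish, the closed point of $\Spec\cO$ is sent into $Z_0^\circ$. Moreover, $\sigma$ and $\sigma'$ vanish on $Z\setminus Z^\circ$.
\end{Lemma}

\begin{proof}
Under the assumption, $h_1$ and $h_2$ lie in $T(\cO)$. Also $c_k\geq0$ gives $\pi_k=0$ for all $k$. Each coordinate of $\fn^-$ occurs in a block $y[k,k]$ with $k\leq r$, so $y\in\fn^-(\cO)$. This proves the first claim.

Let $\zeta\in Z_0$ be a point with $\sigma(\zeta)\neq0$. As $Z_0$ is irreducible, there is an arc as above whose closed point maps to $\zeta$. By \eqref{eq:sigma} all the $a_k$ vanish. By \eqref{eq:steps} so do all the $p_k$ and $q_k$, hence $\zeta\in Z_0^\circ$.

Away from $Z_0$ we have $Z=\Spec R\times\CC^*$. At a point of $\Spec R\setminus Y$ some $f_{kk}$ vanishes, because $f_{kk}$ is a sum of products of sections of weights $(\omega_k,0)$ and $(0,\omega_k)$. So $\sigma$ vanishes on $Z\setminus Z^\circ$. The argument for $\sigma'$ is symmetric.
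\end{proof}

\subsection{Normality of the special fibre}

\begin{Proposition}\label{prop:normal}
The variety $Z_0$ is normal. Each of $\sigma$ and $\sigma'$ vanishes to order at most one along every prime divisor of $Z_0$.
\end{Proposition}

\begin{proof}
Let $\theta$ be a rational form of top degree on $X\times X$ with divisor $-H$. The open subset $Y\times\CC^*\subset Z$ is a principal bundle over $X\times X$ under the torus $T\times T\times\CC^*$. Let $\Theta$ be the product of $\theta$ with the invariant volume form of this torus.

Choose local coordinates $(x,u)$ on $X\times X$ with $\Delta=\{u=0\}$. Near $Z_0^\circ$ we can use as coordinates $\tau$, $x$, $u'=u/\tau$ and those of $T\times T$. Writing $dh/h$ for the invariant form of $T\times T$, we have, up to a unit,
\[
\Theta=\frac{d\tau}{\tau}\wedge\frac{dx\wedge du}{f}\wedge\frac{dh}{h}=\frac{d\tau\wedge dx\wedge du'}{\tau\sigma}\wedge\frac{dh}{h}.
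\]
So $\dv\Theta=-Z_0-\dv\sigma$ on $Z^\circ$, and therefore on $Z$ by Lemma \ref{lem:fg}. In particular $K_Z$ is Cartier. The discrepancy of a divisor $D$ over $Z$ with respect to $(Z,Z_0+\dv\sigma)$ is $\ord_D\Theta$.

On the other hand, $Z$ is birational to the projective variety $X\times X\times(\PP^1)^{2r+1}$. There $-\dv\Theta$ is the sum of the pullbacks of $H$ and of the toric boundary, which is log canonical by Proposition \ref{prop:lc}. Hence $\ord_D\Theta\geq-1$ for every divisorial valuation, and $(Z,Z_0+\dv\sigma)$ is log canonical.

Let $D$ be an exceptional divisor over $Z$. Its discrepancy with respect to $(Z,Z_0)$ is $\ord_D\Theta+\ord_D\sigma$. This exceeds $-1$ if the centre of $D$ lies in $\{\sigma=0\}$. Otherwise, by Lemma \ref{lem:interior}, the centre meets $Z^\circ$. There $Z$ and $Z_0$ are smooth, so the discrepancy again exceeds $-1$. Thus $(Z,Z_0)$ is purely log terminal. The reduced boundary of such a pair is normal \cite[Proposition 5.51]{KM}.

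By adjunction \cite[Theorem 5.50]{KM} the pair $(Z_0,\dv\sigma|_{Z_0})$ is log canonical, so its coefficients are at most one. The same proof applies to $\sigma'$.
\end{proof}

\subsection{Boundary divisors}

\begin{Proposition}\label{prop:boundary}
Let $D$ be a prime divisor of $Z_0$ disjoint from $Z_0^\circ$. There is a root $\alpha\in\Psi$ such that
\[
\ord_D\tilde s\geq m_\alpha(\lambda,\mu)-\deg_\alpha s
\]
for all $\lambda,\mu,k$ and all nonzero $s\in H^0(S^k\Omega^1_X\otimes L_{\lambda+\mu})$.
\end{Proposition}

\begin{proof}
We apply \S\ref{sub:arcs} to the local ring $\cO$ of $Z_0$ along $D$. By Proposition \ref{prop:normal} and \eqref{eq:sigma},
\[
\sum a_k+\sum c_k\leq1,\qquad\sum b_k+\sum c_k\leq1.
\]
By Lemma \ref{lem:interior} the $p_k$ and $q_k$ are not all zero, so by \eqref{eq:steps} the $a_k$ are not all zero. Also $\sum a_k=\sum b_k$ by \eqref{eq:abc}. Therefore all the $c_k$ vanish, and there are indices $i,j\in\{1,\dots,r+1\}$ such that $a_i=b_j=1$ and the other $a_k$ and $b_k$ vanish.

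Now \eqref{eq:steps} gives $p_k=0$ for $k<i$ and $q_k=0$ for $k\geq i$. Moreover $a_k-b_k=(p_k-q_k)-(p_{k-1}-q_{k-1})$, so
\[
p_k-q_k=\sum_{l\leq k}(a_l-b_l).
\]
If $i=j$, all the $p_k$ and $q_k$ would vanish. So $i\neq j$.

Assume $i<j$ and put $\alpha=\alpha_{ij}$. The relations above say that $q_k=0$ and $p_k=\langle\omega_k,\alpha^\vee\rangle$ for all $k$. Hence
\[
v\big(\lambda(h_1)\mu(h_2)\big)=\langle\lambda,\alpha^\vee\rangle.
\]
From \eqref{eq:abc} we also get $\pi_k=\langle\omega_k,\alpha^\vee\rangle$ for $1\leq k\leq r$, and $\pi'_k=1$ for $i<k<j$. By Lemma \ref{lem:poles} there are $u\in U(\cO)$, $y_0\in\fg(\cO)$ and $z\in K$ with $v(z)=-1$ such that
\[
\Ad(u)^{-1}y\equiv y_0+zf_\alpha\pmod{\fb(K)}.
\]
By \eqref{eq:equiv} we have $s(g,y)=s(gu,y_0+zf_\alpha)$. This is a polynomial in $z$ of degree at most $\deg_\alpha s$, with coefficients in $\cO$. So $v(\tilde s)\geq\langle\lambda,\alpha^\vee\rangle-\deg_\alpha s$.

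If $j<i$, put $\alpha=\alpha_{ji}$. Then $p_k=0$ and $q_k=\pi_k=\langle\omega_k,\alpha^\vee\rangle$, while $\pi_k'=1$ for $j<k<i$. The same argument gives $v(\tilde s)\geq\langle\mu,\alpha^\vee\rangle-\deg_\alpha s$.
\end{proof}

\section{The images of the Gaussian maps}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{mainA}]
By Lemma \ref{lem:degrees}, \ref{A-i} implies \ref{A-ii}, and clearly \ref{A-ii} implies \ref{A-iii}. Let $s\neq0$ satisfy \ref{A-iii}.

Suppose first that $N\geq2$. The function $\tilde s$ is regular on $Z_0^\circ$. By Proposition \ref{prop:boundary} it has no pole along the remaining prime divisors of $Z_0$. As $Z_0$ is normal, $\tilde s$ is regular on $Z_0$, and \eqref{eq:criterion} gives \ref{A-i}.

If $N=1$, then $X=\PP^1$, the weights are integers and $\deg_\alpha s=k$. Thus $k\leq\min(\lambda,\mu)$. In this range $H^1(\cO_{\PP^1\times\PP^1}(\lambda-k-1,\mu-k-1))=0$, so $\gamma_k$ is surjective.
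\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Lemma \ref{lem:fusion} and Theorem \ref{mainA} give
\[
\dim Q(\lambda,\mu)_k\leq\dim\img\gamma_k=\dim(V_\lambda*V_\mu)_k.
\]
So the surjection $Q(\lambda,\mu)\to V_\lambda*V_\mu$ is an isomorphism, which is \ref{B-i}.

If $(\lambda,\mu)$ is balanced, then $m_\alpha(\lambda,\mu)=\lfloor\langle\lambda+\mu,\alpha^\vee\rangle/2\rfloor$ for $\alpha\in\Psi$. By Lemma \ref{lem:degrees} every section satisfies the last condition of Theorem \ref{mainA}, so all the $\gamma_k$ are surjective. Lemma \ref{lem:fusion} then gives $\dim W_2(\lambda+\mu)_k\leq\dim(V_\lambda*V_\mu)_k$, and \ref{B-ii} follows.

In the situation of \ref{B-iii}, the $k$-th Gaussian maps of the two pairs have the same target. By Theorem \ref{mainA} the image for $(\lambda,\mu)$ is contained in the image for $(\lambda',\mu')$. We conclude by summing over $k$, dualizing and using complete reducibility.
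\end{proof}

\begin{Corollary}\label{cor:vanishing}
If $(\lambda,\mu)$ is balanced, then $H^1(X\times X,\cI_\Delta^k\otimes L_\lambda\boxtimes L_\mu)=0$ for all $k\geq0$.
\end{Corollary}

\begin{proof}
For $k=0$ this is the Borel--Weil--Bott theorem. Since $\gamma_k$ is surjective, the group for $k+1$ injects into the group for $k$.
\end{proof}

\begin{Remark}\label{rem:partial}
Suppose that $L_\lambda$ and $L_\mu$ come from a partial flag variety $X'$. The projection $X\times X\to X'\times X'$ is smooth and maps one diagonal onto the other, so both diagonals define the same spaces $F^k_{\lambda,\mu}$. The Gaussian maps commute with the pullback of symmetric differentials, which is injective. Hence Theorem \ref{mainA} also describes the images on $X'$. For balanced pairs, surjectivity and Corollary \ref{cor:vanishing} hold on $X'$ as well.
\end{Remark}

\begin{Example}
In the symplectic case, the hypothesis of Theorem \ref{mainB} \ref{B-iii} is weaker than the one in \cite{CFS}, which involves all the positive roots. For $\Sp_4$ take $(\lambda,\mu)=(2\omega_1,\omega_2)$ and $(\lambda',\mu')=(\omega_1+\omega_2,\omega_1)$. The inequalities hold on $\Psi$ and fail for $\varepsilon_1+\varepsilon_2$. Denoting representations by their dimensions, one has indeed
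\[
10\otimes5=35\oplus10\oplus5,\qquad16\otimes4=35\oplus14\oplus10\oplus5.
\]
\end{Example}

\section{Further directions}\label{sec:further}

Section \ref{sec:gauss} does not depend on the type of $G$, while the rest of the proof relies on the minors of Lemma \ref{lem:minors}.

\begin{Question}
For which orthogonal and exceptional groups are the first two conditions of Theorem \ref{mainA} equivalent?
\end{Question}

The order of vanishing along $\Delta$ accounts only for two factors. With more factors, the natural replacement for the tangent bundle of $X$ is a space of higher jets.

\begin{Question}
Is the corresponding degeneration of $G/U\times\dots\times G/U$ normal, and what are its boundary divisors?
\end{Question}

Finally, we used characteristic zero for finite generation and normality, whereas the splittings of \cite{LT,thomsen} exist in positive characteristic.

\begin{Question}
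Does Theorem \ref{mainA} hold over every algebraically closed field?
\end{Question}

\appendix

\section{A technical lemma for Proposition \ref{prop:boundary}}

We keep the notation of \S\ref{sub:arcs} and fix a uniformizer $\varpi$ of $\cO$.

\begin{Lemma}\label{lem:poles}
Let $y\in\fn^-(K)$ and $\alpha=\alpha_{ij}$, with $1\leq i<j\leq r+1$. Assume that $\pi_k=\langle\omega_k,\alpha^\vee\rangle$ for $1\leq k\leq r$, and that $\pi'_k=1$ for $i<k<j$. Then there are $u\in U(\cO)$ and $z\in K$ with $v(z)=-1$ such that
\[
\Ad(u)^{-1}y\in zf_\alpha+\fg(\cO)+\fb(K).
\]
\end{Lemma}

\begin{proof}
Conjugation by $U(\cO)$ multiplies each block $y[c,e]$ on both sides by matrices invertible over $\cO$. So it preserves the hypotheses. After each conjugation we replace $y$ by its strictly lower triangular part.

\emph{The special linear case.} Every entry below the diagonal lies in some block $y[k,k]$, so it has at most a simple pole. Let $\bar y$ be the reduction of $\varpi y$. The hypotheses give:
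\begin{enumerate}[label=(\alph*)]
\item $\bar y[k,k]=0$ for $k<i$ and for $k\geq j$;
\item $\bar y[k,k]$ has rank one for $i\leq k<j$;
\item $\bar y[k-1,k]\neq0$ for $i<k<j$.
\end{enumerate}
By (a), $\bar y_{pq}=0$ unless $i\leq q<p\leq j$.

We claim that column $i$ of $\bar y[k,k]$ is nonzero for $i\leq k<j$. For $k=i$ it is the only column that can be nonzero. Suppose the claim holds for $k-1$. By (c), the rank one matrix $\bar y[k-1,k-1]$ has a nonzero entry in a row $p>k$. So its nonzero column $i$ has a nonzero entry in row $p$, which proves the claim for $k$. Taking $k=j-1$ we get $\bar y_{ji}\neq0$.

Choose $u\in U(\cO)$ with
\begin{equation}\label{eq:u}
ue_j=\sum_{i<p\leq j}\frac{y_{pi}}{y_{ji}}\,e_p.
\end{equation}
Recall that $\bar y$ kills $e_1,\dots,e_{i-1}$. So, after conjugating by $u$, column $i$ of $\bar y$ is a nonzero multiple of $e_j$. By (b), $\bar y$ is now supported on row $j$. Conjugate once more by the element which sends $e_q$ to $e_q-(y_{jq}/y_{ji})e_i$ for $i<q<j$ and fixes the other basis vectors. Then $\bar y_{ji}$ is the only nonzero entry of $\bar y$, as required.

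\emph{The symplectic case with $j\leq r$.} Here $\pi_r=0$, so the lower left $r\times r$ block of $y$ is integral. Modulo $\fg(\cO)$, the matrix $y$ therefore lies in the Levi subalgebra $\mathfrak{gl}_r(K)$. Its upper left block has at most simple poles and satisfies (a), (b) and (c). We conclude by the previous argument, applied inside $\GL_r\subset\Sp_{2r}$.

\emph{The symplectic case with $j=r+1$.} By the symmetry $y_{pq}=\pm y_{q'p'}$, the blocks $y[c,e]$ and $y[n-e,n-c]$ have the same minors up to sign. Hence $y$, seen as an $n\times n$ matrix, has at most simple poles and satisfies (a), (b) and (c) with $i'=n+1-i$ in place of $j$. As before, $\bar y_{i'i}\neq0$.

For each $p<i'$ there is a positive root vector of $\fg$ sending $e_{i'}$ to $e_p$. Using the corresponding root subgroups for decreasing $p$, we find $u\in U(\cO)$ satisfying \eqref{eq:u} with $i'$ in place of $j$. After conjugating by $u$, the matrix $\bar y$ is supported on row $i'$. By the symmetry it is also supported on column $i$. So it is a nonzero multiple of $f_{2\varepsilon_i}$.
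\end{proof}

\end{document}
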